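\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Maximal averages over ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The exact range of $L^p$ boundedness is found for two multi-parameter
versions of the spherical maximal function on $\R^n$, $n\ge4$. For
axis-parallel ellipsoids it is the conjectured range $p>\frac{n+1}{n-1}$.
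For ellipsoids of arbitrary orientation and bounded eccentricity it is
$p>2$, independently of the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma$ be the rotation invariant probability measure on $S^{n-1}$.
For a positive definite symmetric $n\times n$ matrix $T$ and a continuous
function $f$ on $\R^n$, put
\[
A_Tf(x):=\int_{S^{n-1}}f(x-T\omega)\,\ud\sigma(\omega).
\]
This is an average over an ellipsoid centred at $x$. The supremum of
$|A_Tf|$ over scalar matrices is the spherical maximal function. By the
theorems of Stein \cite{Stein76} and Bourgain \cite{Bourgain86}, it is
bounded on $L^p$ precisely for $p>\frac n{n-1}$. Allowing the shape to vary
leads to the operators
\[
M_{\mathrm{st}}f:=\sup_{T\text{ diagonal}}|A_Tf|,
\qquad
M_\kappa f:=\sup_{\|T\|\,\|T^{-1}\|\le\kappa}|A_Tf|\quad(\kappa>1).
\]
The first is the \emph{strong spherical maximal operator}. In the second
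the orientation is free, and some bound $\kappa$ on the eccentricity is
needed. Without it the averages degenerate to averages over arbitrary
segments, and Besicovitch sets rule out every finite $p$.

In the plane, maximal averages over ellipses were studied by Erdo\u{g}an
\cite{Erdogan}. The first $L^p$ bounds with $p<\infty$ are due to Lee, Lee
and Oh \cite{LLO1}, and sharp exponents came from the work of Chen, Guo and
Yang \cite{CGY} and Zahl \cite{Zahl}. For ellipses of arbitrary orientation
the critical exponent is $4$. In higher dimensions, Lee, Lee and Oh
\cite{LLO2} proved that $M_{\mathrm{st}}$ is bounded for
$p>\frac{2(n+1)}{n-1}$. Hickman and Zahl \cite{HZ} improved this to $p>2$
for all $n\ge3$. Their result matches the conjectured range
$p>\frac{n+1}{n-1}$ when $n=3$, but leaves a gap when $n\ge4$. For
$M_\kappa$, the best range in higher dimensions that we know of is $p>4$,
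which comes from the planar theory and the method of rotations. See
\cite{RS} for a survey of related problems.

We determine the range of both operators in all dimensions $n\ge4$. The
first theorem settles the remaining cases of the conjecture in \cite{HZ}.

\begin{theorem}\label{strong theorem}
Let $n\ge4$ and $1\le p\le\infty$. The a priori estimate
\[
\|M_{\mathrm{st}}f\|_{L^p(\R^n)}\le C_{n,p}\|f\|_{L^p(\R^n)}
\]
holds if and only if $p>\frac{n+1}{n-1}$.
\end{theorem}

If rotations are allowed, then the critical exponent no longer tends to $1$
with the dimension, however close the ellipsoids are to spheres.

\begin{theorem}\label{general theorem}
Let $n\ge4$, $\kappa>1$ and $1\le p\le\infty$. The a priori estimate
\[
\|M_\kappa f\|_{L^p(\R^n)}\le C_{n,p,\kappa}\|f\|_{L^p(\R^n)}
\]
holds if and only if $p>2$.
\end{theorem}

The proof of Theorem \ref{strong theorem} uses only classical tools. The
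proof of Theorem \ref{general theorem} also uses one planar estimate from
\cite{LLO1}, stated below as Theorem \ref{planar theorem}. We do not
determine the range of $M_\kappa$ for $n=3$. There it is strictly smaller
than $p>2$, since $p\ge5/2$ is necessary.

Our approach has parallels in the work of Beltran, Guo, Hickman and Seeger
\cite{BGHS} on the circular maximal function of Heisenberg radial
functions. They show how a maximal operator can be estimated when the usual
curvature conditions fail, and two of their devices resemble ones used here.

\subsection*{\it Structure of the paper}
Section \ref{strategy section} describes the degeneracies and the way they
are handled. The sufficiency part of Theorem \ref{strong theorem} is proved
in Section \ref{strong section}. Section \ref{shell section} contains the
$L^2$ estimate behind Theorem \ref{general theorem}, and Section
\ref{Lp section} passes from it to $L^p$. The counterexamples are in
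Section \ref{necessity section}. An appendix records a bound for
oscillatory integrals with quadratic phases.

\subsection*{\it Notational conventions}
Constants implicit in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $n$,
$p$, $\kappa$ and fixed cutoff functions. We fix an even function
$\eta\in C_c^\infty(\R)$, equal to $1$ on $[-1,1]$ and supported in
$[-2,2]$, and set $\beta(\tau):=\eta(\tau)-\eta(2\tau)$. For vectors $r,y$
we write $r\circ y:=(r_1y_1,\dots,r_ny_n)$. The maximal operator over
axis-parallel rectangles is denoted by $\cM$; it is bounded on $L^p$ for
$p>1$. In proving upper bounds we take $f\in C_c^\infty(\R^n)$. Suprema are
linearised by measurable choices of the parameters, which may be assumed to
take finitely many values.

\section{Proof strategy}\label{strategy section}

Both operators are split into pieces of frequency $\lambda$, and the main
task is to bound each piece on $L^2$. After linearising the supremum, a
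$TT^*$ argument leads to the interaction of two ellipsoids
\[
(y-x)\cdot B(y-x)=1,\qquad (y-x')\cdot B'(y-x')=1,
\]
where $B$ and $B'$ depend on the centres in an arbitrary way. At a point
$y$ of tangency there is a number $\theta$ such that
\begin{equation}\label{tangency}
(\theta B-B')(y-x)=B'(x-x').
\end{equation}
The strength of the interaction is governed by the restriction of the
quadratic form $\theta B-B'$ to the common tangent plane. For two spheres
with distinct centres this form is definite. For ellipsoids it can be
degenerate, and we deal with this in two ways.

\begin{enumerate}[i)]
\item \emph{Freezing a spatial variable.} In \cite[\S4.1, \S7.3]{BGHS} a
degeneracy of the rotational curvature is removed by freezing one
coordinate of the centre and letting the dilation parameter take its place.
A similar exchange works for $M_{\mathrm{st}}$. Suppose that $B,B'$ are
diagonal, $x_n=x_n'$ and $y_n\ne x_n$. By \eqref{tangency} the last
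diagonal entry of $\theta B-B'$ vanishes, while the $i$th entry is nonzero
whenever $x_i\ne x_i'$. The tangent plane is a graph over the first $n-1$
coordinates. Hence, for centres in a common hyperplane $x_n=c$, the form is
nondegenerate unless another coordinate of $x-x'$ vanishes.

\item \emph{Isolating the degenerate set.} For $M_\kappa$ the degeneracy is
more severe, since two ellipsoids may touch along a whole hyperplane
section. Our argument resembles the treatment of the cinematic curvature in
\cite[\S8]{BGHS}: we show that the degenerate configurations form a small
set, and then use a local smoothing estimate with an unspecified gain to
sum over the frequencies. Here the small set is a set of pairs of centres.
It depends on the linearisation, and its size has to be found by a counting
argument.
\end{enumerate}

Several other ingredients are familiar. Writing the measure on a quadric as
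a superposition of products of Gaussians is the starting point of the circle
method, as in \cite{MSW}. Lemma \ref{modulation lemma} is a product version
of the $TT^*$ argument of Stein and Wainger \cite{SW}; its exponent $1/4$
is that of the one-dimensional Schr\"odinger maximal estimate
\cite{Carleson}, whose multi-parameter analogues are studied in \cite{SS}.
A different restriction of the centres, to a line, is used in \cite{HZ}.
Counting tangencies through common neighbours goes back to \cite{KW}.

\section{The strong spherical maximal function}\label{strong section}

\subsection{Frequency decomposition}
We may assume $f\ge0$. Each $\omega\in S^{n-1}$ has a coordinate of modulus
at least $n^{-1/2}$. After permuting and reflecting coordinates, it
therefore suffices to treat the part of $\sigma$ where
$\omega_n\ge n^{-1/2}$.

Write the diagonal entries of $T$ as $r_is_i$, with $r_i\in2^\Z$ and
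$s_i\in[1,2)$. The image of $\sigma$ under $\omega\mapsto s\circ\omega$ is
a bounded multiple of $\delta(\Phi_s)$, where
\[
\Phi_s(y):=y_n^2+\sum_{i<n}(s_n/s_i)^2y_i^2-s_n^2.
\]
The defining function is normalised so that no parameter multiplies
$y_n^2$. Choose nonnegative functions $\chi\in C_c^\infty((-3,3))$ and
$\chi_0\in C_c^\infty((0,3))$, equal to $1$ on $[-2,2]$ and $[n^{-1/2},2]$
respectively. With $a(y):=\chi_0(y_n)\prod_{i<n}\chi(y_i)$, the average in
question is bounded by a constant times
\[
\int f(x-r\circ y)\,a(y)\,\delta(\Phi_s(y))\,\ud y.
\]
Insert $\delta(\Phi_s)=(2\pi)^{-1}\int e^{i\tau\Phi_s}\ud\tau$ and
$1=\eta(\tau)+\sum_{j\ge1}\beta(2^{-j}\tau)$. The term containing $\eta$ is
$O(\cM f(x))$. For $\lambda=2^j$ define
\[
A^\lambda_{r,s}f(x):=\iint f(x-r\circ y)\,a(y)\,e^{i\tau\Phi_s(y)}
\beta(\tau/\lambda)\,\ud\tau\,\ud y,
\qquad M^\lambda f:=\sup_{r,s}|A^\lambda_{r,s}f|.
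\]

\begin{proposition}\label{strong L2}
For $\lambda\ge2$,
$\|M^\lambda f\|_2\lesssim\lambda^{-(n-3)/4}\|f\|_2$.
\end{proposition}

\begin{proof}[Proof of sufficiency in Theorem \ref{strong theorem},
assuming Proposition \ref{strong L2}]
Taking absolute values in the definition gives
$M^\lambda f\lesssim\lambda\cM f$. Hence $M^\lambda$ has norm $O(\lambda)$
on $L^{p_0}$ for each $p_0>1$. By interpolation,
\[
\|M^\lambda\|_{p\to p}\lesssim\lambda^{1-\vartheta(n+1)/4},
\qquad\frac1p=\frac{1-\vartheta}{p_0}+\frac\vartheta2 .
\]
If $\frac{n+1}{n-1}<p<2$ and $p_0$ is close to $1$, then
$\vartheta>\frac4{n+1}$ and we can sum over $\lambda$. The remaining
exponents follow by interpolation with the trivial $L^\infty$ bound for
$M_{\mathrm{st}}$.
\end{proof}

\subsection{A maximal oscillatory integral}
For a function $g$ on $\R^m$ let
\[
\cC_\lambda g(x):=\sup_{r,b}\Big|\int_{\R^m}g(x-r\circ y)
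\prod_{i=1}^me^{ib_iy_i^2}\chi(y_i)\,\ud y\Big|,
\]
where the supremum is over all $r_i>0$ and $\lambda/8\le|b_i|\le8\lambda$.

\begin{lemma}\label{modulation lemma}
$\|\cC_\lambda g\|_{L^2(\R^m)}\lesssim_m\lambda^{-m/4}\|g\|_{L^2(\R^m)}$.
\end{lemma}

\begin{proof}
Let $L$ be a linearisation, with parameters $r(x)$ and $b(x)$. The kernel
of $LL^*$ at $(x,x')$ is a product of $m$ one-dimensional integrals.
Consider one factor and drop the index $i$. Write $r,b$ for the parameters
at $x$ and $r',b'$ for those at $x'$, and put $z=x'-x$. By symmetry assume
$r\le r'$. A change of variable shows that the factor has the modulus of
\[
\frac1{r'}\int e^{i(du^2+2wu)}\chi(u)\chi\Big(\frac{z+ru}{r'}\Big)\ud u,
\qquad d=b-\frac{b'r^2}{r'^2},\quad w=-\frac{b'rz}{r'^2}.
\]
It vanishes unless $|z|\le6r'$. If $r\le r'/16$, then $|d|\gtrsim\lambda$;
otherwise $|w|\gtrsim\lambda|z|/r'$. In both cases
$|d|+|w|\gtrsim\lambda|z|/r'$. By Lemma \ref{quadratic lemma} the factor is
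$O(\lambda^{-1/2}\phi_{r'}(z))$, where
\[
\phi(z):=|z|^{-1/2}\one_{[-6,6]}(z),\qquad\phi_r(z):=r^{-1}\phi(z/r).
\]
Thus the kernel of $LL^*$ is bounded by a constant times
\[
\lambda^{-m/2}\sum_{S\subseteq\{1,\dots,m\}}\
\prod_{i\in S}\phi_{r_i(x)}(x_i-x_i')
\prod_{i\notin S}\phi_{r_i(x')}(x_i-x_i').
\]
For each $S$ define
\[
U_Sh(x):=\int h(y_S,x_{S^c})\prod_{i\in S}\phi_{r_i(x)}(x_i-y_i)\,\ud y_S,
\]
with $U_\emptyset$ the identity. The function $\phi$ is even, integrable
and nonincreasing on $(0,\infty)$. So $U_S$ is dominated by an iterate of
one-dimensional Hardy--Littlewood maximal operators, and is uniformly
bounded on $L^2$. Integrate the term indexed by $S$ against
$|g(x)g(x')|$, first in the variables $x_S$ and $x'_{S^c}$. The result is
\[
\big\langle U_S^*|g|,\,U_{S^c}^*|g|\big\rangle\lesssim\|g\|_2^2 .
\]
Hence $\|LL^*\|_{2\to2}\lesssim\lambda^{-m/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{strong L2}}
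For $k\in\Z$ let $G_kf$ be the supremum of $|A^\lambda_{r,s}f|$ over all
$(r,s)$ with $r_n=2^k$. Write $x=(\bar x,x_n)\in\R^{n-1}\times\R$.

\subsubsection*{The estimate with $x_n$ frozen}
Take $k=0$, fix $x_n$, and put
\[
F_\tau(\bar x):=\int e^{i\tau y^2}\chi_0(y)f(\bar x,x_n-y)\,\ud y .
\]
This function does not depend on the parameters $(r,s)$. We have
\[
A^\lambda_{r,s}f(x)=\int\beta(\tau/\lambda)e^{-i\tau s_n^2}
\int_{\R^{n-1}}F_\tau(\bar x-\bar r\circ\bar y)
\prod_{i<n}e^{i\tau(s_n/s_i)^2y_i^2}\chi(y_i)\,\ud\bar y\,\ud\tau .
\]
On the support of the integrand,
$\lambda/8\le|\tau|(s_n/s_i)^2\le8\lambda$. Therefore
\[
G_0f(\bar x,x_n)\lesssim\int_{|\tau|\le2\lambda}
\cC_\lambda F_\tau(\bar x)\,\ud\tau .
\]
Apply Minkowski's inequality, Lemma \ref{modulation lemma} with $m=n-1$,
and the Cauchy--Schwarz inequality in $\tau$. This gives
\[
\|G_0f(\cdot,x_n)\|_2^2\lesssim\lambda^{-(n-1)/2}\,\lambda
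\int\|F_\tau\|_2^2\,\ud\tau .
\]
Since $\chi_0$ is supported away from $0$, we may use $y^2$ as the variable
of integration in $F_\tau$. Plancherel's theorem in $\tau$, the variable
dual to the dilation parameter $s_n^2$, then yields
\begin{equation}\label{frozen}
\|G_0f(\cdot,x_n)\|_2^2\lesssim\lambda^{-(n-3)/2}
\int_0^3\|f(\cdot,x_n-y)\|_2^2\,\ud y .
\end{equation}
Integrating in $x_n$ and rescaling that variable, we obtain
\begin{equation}\label{single scale}
\|G_kf\|_2\lesssim\lambda^{-(n-3)/4}\|f\|_2\qquad\text{uniformly in }k .
\end{equation}

\subsubsection*{The supremum over $k$}
Let $h_\tau(y):=e^{i\tau y^2}\chi_0(y)$ with $|\tau|\sim\lambda$. Choose
$\varphi\in C_c^\infty(\R\setminus\{0\})$ equal to $1$ on
$\{C^{-1}\le|\xi|\le C\}$, with $C$ large. By non-stationary phase,
$(1-\varphi(\xi/\lambda))\widehat{h_\tau}(\xi)$ and its first two
derivatives are $O_N((\lambda+|\xi|)^{-N})$ for every $N$. Its inverse
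Fourier transform is therefore $O(\lambda^{-n-1}(1+|y|)^{-2})$.

Let $\Delta_k$ be the Fourier multiplier operator with symbol
$\varphi(2^k\xi_n/\lambda)$. The last bound implies
$G_k(f-\Delta_kf)\lesssim\lambda^{-n}\cM f$, and so
\[
M^\lambda f\lesssim\lambda^{-n}\cM f
+\Big(\sum_{k\in\Z}|G_k\Delta_kf|^2\Big)^{1/2}.
\]
The proposition follows from \eqref{single scale} and
$\sum_k\|\Delta_kf\|_2^2\lesssim\|f\|_2^2$. \qed

\medskip
\noindent{\it Remark.} If the diagonal entries of $T$ are confined to
$[1,2)$, then the piece of frequency $\lambda$ has norm $O(\lambda)$ on
$L^1$ itself. Since \eqref{single scale} has no logarithmic loss,
Bourgain's interpolation argument \cite{Bourgain85} shows that this local
operator is of restricted weak type $(p,p)$ at $p=\frac{n+1}{n-1}$.

\section{$L^2$ bounds for ellipsoidal shells}\label{shell section}

Let $\cB$ be the set of symmetric matrices with
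$(2\kappa)^{-2}I\le B\le I$. For $\lambda\ge2$ define
\[
N_\lambda f(x):=\sup_{B\in\cB}\ \lambda
\int_{|y\cdot By-1|\le1/\lambda}|f(x-y)|\,\ud y .
\]

\begin{proposition}\label{shell L2}
If $n\ge4$, then
$\|N_\lambda f\|_2\lesssim(\log\lambda)^{3/2}\|f\|_2$.
\end{proposition}

\subsection{Degenerate pairs}
Fix a linearisation $B(x)\in\cB$, and put
\[
Q_x(y):=(y-x)\cdot B(x)(y-x)-1 .
\]
Choose a nonnegative Schwartz function $\psi$ on $\R$ with $\psi\ge1$ on
$[-1,1]$ and $\widehat\psi$ supported in $[-1,1]$. Choose a smooth
$\zeta\ge0$ on $\R^n$, equal to $1$ for $|y|\le3\kappa$ and supported where
$|y|\le4\kappa$. It suffices to bound the operator with kernel
$k_x(y):=\lambda\psi(\lambda Q_x(y))\zeta(y-x)$. Composing it with its
adjoint gives the kernel
\[
K(x,x'):=\int k_x(y)k_{x'}(y)\,\ud y ,
\]
which vanishes unless $|x-x'|\le8\kappa$.

Set $\Theta:=[(8\kappa^2)^{-1},8\kappa^2]$ and $c_0:=(8\kappa)^{-1}$. Given
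a pair $(x,x')$, we abbreviate
\[
B:=B(x),\qquad B':=B(x'),\qquad w:=B'(x'-x).
\]

\begin{definition}\label{degenerate definition}
For $\epsilon\ge0$, let $\Gamma_\epsilon$ be the set of pairs $(x,x')$ for
which there exist $\theta\in\Theta$, a unit vector $v$ and $\mu,\nu\in\R$
such that
\[
\|\theta B-B'-\mu vv^\top\|\le\epsilon,\qquad
|w-\nu v|\le n\epsilon,\qquad|\mu|\ge c_0|w| .
\]
\end{definition}

For $\epsilon=0$ these conditions imply that $\theta Q_x-Q_{x'}$ is a
quadratic polynomial in the single variable $v\cdot y$. This is the
situation of two ellipsoids touching along a hyperplane section. The next
two lemmas show that only pairs close to this situation interact strongly,
and that there are few of them.

\begin{lemma}\label{kernel lemma}
If $r:=|x-x'|\in(0,8\kappa]$, then
\[
K(x,x')\lesssim(\log\lambda)^2\Big(\frac1r+
\sum_{\substack{\epsilon\in2^\Z\\1/\lambda\le\epsilon\le r}}
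\frac{\one_{\Gamma_\epsilon}(x,x')}{(r\epsilon)^{1/2}}\Big).
\]
\end{lemma}

\begin{lemma}\label{counting lemma}
Let $0<\epsilon\le r\le16\kappa$. The integral operator whose kernel is the
indicator function of
\[
\Gamma_{\epsilon,r}:=\{(x,x')\in\Gamma_\epsilon:\ r/2<|x-x'|\le r\}
\]
has norm $O(r^{n-1/2}\epsilon^{1/2})$ on $L^2(\R^n)$, uniformly in the
function $B(\cdot)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{shell L2}, assuming the lemmas]
The function $|z|^{-1}$ is locally integrable. Decomposing $|x-x'|$
dyadically, we find that the operator with kernel $K$ has norm at most a
constant times
\[
(\log\lambda)^2\Big(1+\sum_{r\lesssim1}\ \sum_{1/\lambda\le\epsilon\le r}
(r\epsilon)^{-1/2}\,r^{n-1/2}\epsilon^{1/2}\Big)\lesssim(\log\lambda)^3,
\]
where $r$ and $\epsilon$ run over powers of $2$.
\end{proof}

\subsection{Proof of Lemma \ref{kernel lemma}}
By Fourier inversion and the substitution $y=x+u$,
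\[
K(x,x')\lesssim\iint_{|\tau|,|\tau'|\le\lambda}|J(\tau,\tau')|\,
\ud\tau\,\ud\tau',
\]
where
\[
J(\tau,\tau'):=\int e^{i(u\cdot(\tau B-\tau'B')u+2\tau'w\cdot u)}
\zeta(u)\zeta(u+x-x')\,\ud u .
\]
Put $\theta:=\tau/\tau'$, $R:=|\tau'|$ and $C_\theta:=\theta B-B'$. The area
element is $R\,\ud\theta\,\ud R$, and $|w|\sim r$. There are three regions.

\subsubsection*{The region $\theta\notin\Theta$}
Here every eigenvalue of $\tau B-\tau'B'$ has modulus
$\gtrsim|\tau|+|\tau'|$. Since $n\ge4$, Lemma \ref{quadratic lemma} i) gives
$|J|\lesssim(1+|\tau|+|\tau'|)^{-2}$. The contribution is $O(\log\lambda)$.

\subsubsection*{The region $\theta\in\Theta$, $\|C_\theta\|\le c_0|w|$}
These $\theta$ lie in an interval of length $O(r)$, because
$C_\theta-C_{\theta'}=(\theta-\theta')B$. Lemma \ref{quadratic lemma} ii)
gives $|J|\lesssim(1+Rr)^{-3}$. The contribution is
\[
\lesssim r\int_0^\infty R(1+Rr)^{-3}\,\ud R\lesssim r^{-1}.
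\]

\subsubsection*{The region $\theta\in\Theta$, $\|C_\theta\|>c_0|w|$}
Let $\mu_i$ be the eigenvalues of $C_\theta$, and let $w_i$ be the
coordinates of $w$ in a corresponding orthonormal eigenbasis. Order the
basis so that the numbers $m_i:=|\mu_i|+|w_i|$ are nonincreasing. By Lemma
\ref{quadratic lemma} i),
\begin{equation}\label{four factors}
|J|\lesssim\prod_{i=1}^4(1+Rm_i)^{-1/2}.
\end{equation}
We bound each $m_i$ from below. Clearly $m_1\gtrsim r$. Next, let
\[
\epsilon_*:=\min\big\{r,\ \inf\{\epsilon:(x,x')\in\Gamma_\epsilon\}\big\}.
\]
If $m_2<c_0|w|$, then $|\mu_1|=\|C_\theta\|>c_0|w|$. Taking $v$ to be the
first eigenvector, we see that $(x,x')\in\Gamma_{m_2}$. Hence
$m_2\gtrsim\epsilon_*$ in all cases. Finally, let $\Lambda$ be the spectrum
of $B^{-1/2}B'B^{-1/2}$. Since
$C_\theta=B^{1/2}(\theta I-B^{-1/2}B'B^{-1/2})B^{1/2}$, we have
\[
m_3,\,m_4\ge\min_i|\mu_i|\gtrsim\dist(\theta,\Lambda).
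\]
For $R\le\lambda$, \eqref{four factors} now gives
\[
|J|\lesssim\frac1{R\,\big(r(\epsilon_*+\lambda^{-1})\big)^{1/2}}
\cdot\frac1{1+R\dist(\theta,\Lambda)} .
\]
The set $\Lambda$ has at most $n$ points, so the last factor has integral
$O((1+R)^{-1}\log\lambda)$ over $\Theta$. Integrating against $R\,\ud R$,
we find that this region contributes
\[
\lesssim(\log\lambda)^2\big(r(\epsilon_*+\lambda^{-1})\big)^{-1/2}.
\]
If $\epsilon_*+\lambda^{-1}\ge r/2$, this is $O(r^{-1}(\log\lambda)^2)$.
Otherwise let $\epsilon$ be the least power of $2$ exceeding
$\epsilon_*+\lambda^{-1}$. Then $1/\lambda\le\epsilon\le r$ and
$(x,x')\in\Gamma_\epsilon$, and the lemma follows. \qed

\subsection{Proof of Lemma \ref{counting lemma}}
For $x_1\ne x_2$ put $\rho:=|x_1-x_2|$ and
\[
E(x_1,x_2):=\{x':(x_1,x')\in\Gamma_{\epsilon,r}
\text{ and }(x_2,x')\in\Gamma_{\epsilon,r}\}.
\]
The composition of our operator with its adjoint has kernel $|E(x_1,x_2)|$,
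which vanishes for $\rho>2r$. We claim that
\begin{equation}\label{codegree}
|E(x_1,x_2)|\lesssim r^n\epsilon/\rho .
\end{equation}
Granting this, Schur's test bounds the norm of the composition by
$O(r^{2n-1}\epsilon)$, which proves the lemma. The claim is trivial for
$\epsilon\ge\rho$, so assume $\epsilon<\rho\le2r$.

Let $H_x$ be the affine map $H_x(y):=B(x)(y-x)$, and write $B_i:=B(x_i)$.
We identify an affine map $y\mapsto L(y-x_1)+b$ with the matrix
$[L\,|\,b]$, and use the operator norm of this matrix.

Fix $x'\in E(x_1,x_2)$. For $i=1,2$, let $\theta_i,v_i,\mu_i,\nu_i$ be given
by Definition \ref{degenerate definition} for the pair $(x_i,x')$. Then
\begin{equation}\label{rank one}
\theta_iH_{x_i}-H_{x'}=v_i\ell_i+O(\epsilon),\qquad
\ell_i(y):=\mu_i\,v_i\cdot(y-x_i)+\nu_i .
\end{equation}
Since $|\nu_i|\lesssim r\lesssim|\mu_i|$, the affine function $\ell_i$ has
norm $O(|\mu_i|)$. Evaluating \eqref{rank one} at $y=x'$ gives
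\begin{equation}\label{direction}
B_i(x'-x_i)=O(r)\,v_i+O(\epsilon).
\end{equation}
We shall confine one of $v_1,v_2$ to a neighbourhood of a plane determined
by $x_1$ and $x_2$.

\subsubsection*{Construction of the plane}
Subtracting the two identities \eqref{rank one} eliminates $H_{x'}$:
\[
\theta_1H_{x_1}-\theta_2H_{x_2}=v_1\ell_1-v_2\ell_2+O(\epsilon).
\]
In particular, $\theta_1B_1-\theta_2B_2$ maps any unit vector orthogonal to
$v_1$ and $v_2$ to a vector of size $O(\epsilon)$. It follows that
$\theta_2/\theta_1$ lies within $O(\epsilon)$ of an eigenvalue $\gamma\sim1$
of $B_2^{-1/2}B_1B_2^{-1/2}$. Therefore
\begin{equation}\label{rank two}
D:=H_{x_1}-\gamma H_{x_2}
=\theta_1^{-1}(v_1\ell_1-v_2\ell_2)+O(\epsilon).
\end{equation}
Given $x_1$ and $x_2$, there are at most $n$ possibilities for $D$. For
each of them fix a singular value decomposition. Let $u_1,u_2$ be the left
singular vectors for the two largest singular values, and let
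$\Pi:=\operatorname{span}\{u_1,u_2\}$. The largest singular value satisfies
\[
\|D\|\ge|D(x_1)|=\gamma|B_2(x_1-x_2)|\gtrsim\rho ,
\]
and by \eqref{rank two} the third is $O(\epsilon)$.

\subsubsection*{The distance to the plane}
Suppose that $|\mu_1|\ge|\mu_2|$; the other case is the same with the
indices exchanged. Put $\alpha:=|\mu_1|\,|v_1\wedge v_2|$.

If $e$ is a unit vector orthogonal to $\Pi$, then $e^\top D=O(\epsilon)$.
The linear part of \eqref{rank two} then gives
\[
\mu_1(e\cdot v_1)v_1-\mu_2(e\cdot v_2)v_2=O(\epsilon).
\]
Taking the wedge product with $v_2$ and maximising over $e$, we obtain
\begin{equation}\label{first angle}
\alpha\dist(v_1,\Pi)\lesssim\epsilon .
\end{equation}

On the other hand, \eqref{rank two} shows that the component of $D$
orthogonal to $v_1$ has norm $O(\alpha+\epsilon)$. The matrix $D$ maps some
unit vector to $\|D\|u_1$. Hence
\begin{equation}\label{second angle}
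\dist(v_1,\Pi)\le|u_1\wedge v_1|\lesssim(\alpha+\epsilon)/\rho .
\end{equation}
Use \eqref{first angle} if $\alpha\ge(\epsilon\rho)^{1/2}$, and
\eqref{second angle} otherwise. In either case
\[
\dist(v_1,\Pi)\lesssim(\epsilon/\rho)^{1/2}.
\]

\subsubsection*{Conclusion}
We have $\epsilon\lesssim r(\epsilon/\rho)^{1/2}$. By \eqref{direction},
every $x'\in E(x_1,x_2)$ therefore lies within $O(r(\epsilon/\rho)^{1/2})$
of one of the at most $2n$ affine planes $x_i+B_i^{-1}\Pi$. It also lies
within distance $r$ of $x_1$. Thus
\[
|E(x_1,x_2)|\lesssim r^n(\epsilon/\rho)^{(n-2)/2},
\]
and \eqref{codegree} follows because $n\ge4$. \qed

\section{$L^p$ theory for general ellipsoids}\label{Lp section}

For $B\in\cB$ let $\sigma_B:=\delta(y\cdot By-1)$. For $j\in\Z$ let $P_j$
be the Fourier multiplier operator with symbol $\beta(2^{-j}|\xi|)$, and
set
\[
M_jf:=\sup_{B\in\cB}|\sigma_B*P_jf| .
\]

\begin{proposition}\label{Lp proposition}
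Let $n\ge4$ and $2<p<\infty$. There is $\varepsilon_p>0$ such that
$\|M_jf\|_p\lesssim2^{-\varepsilon_pj}\|f\|_p$ for all $j\ge1$.
\end{proposition}

\subsection{The global maximal function}
We first deduce the sufficiency part of Theorem \ref{general theorem}. The
case $p=\infty$ is trivial.

Any $T$ with $\|T\|\|T^{-1}\|\le\kappa$ can be written as $2^kB^{-1/2}$,
with $k\in\Z$ and $B\in\cB$. Then $A_Tf$ is a bounded multiple of
$\sigma_{B,k}*f$, where $\sigma_{B,k}$ is the image of $\sigma_B$ under
dilation by $2^k$. The part of $f$ with frequencies $O(2^{-k})$ contributes
$O(\cM f)$, so
\[
M_\kappa f\lesssim\cM f+\sum_{j\ge1}\Big(\sum_{k\in\Z}\
\sup_{B\in\cB}|\sigma_{B,k}*P_{j-k}f|^p\Big)^{1/p}.
\]
Put $\widetilde P_l:=P_{l-1}+P_l+P_{l+1}$, so that $P_l=P_l\widetilde P_l$.
By Proposition \ref{Lp proposition} and rescaling, the $j$th term has $L^p$
norm
\[
\lesssim2^{-\varepsilon_pj}
\Big(\sum_l\|\widetilde P_lf\|_p^p\Big)^{1/p}
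\lesssim2^{-\varepsilon_pj}\|f\|_p .
\]
The last inequality holds for $p\ge2$, by interpolation between $2$ and
$\infty$. Summing in $j$ completes the deduction. \qed

\subsection{A gain at one exponent}
We use the following planar estimate.

\begin{theorem}[Lee, Lee and Oh \cite{LLO1}]\label{planar theorem}
There exist $2<q<\infty$ and $\varepsilon>0$ with the following property.
Let $\mathcal K$ be a compact set of positive definite $2\times2$ matrices.
If $k\ge1$ and $g\in L^q(\R^2)$ has Fourier support in
$\{2^{k-2}\le|\xi|\le2^{k+2}\}$, then
\[
\Big\|\sup_{B\in\mathcal K}|\delta(y\cdot By-1)*g|\Big\|_{L^q(\R^2)}
\lesssim_{\mathcal K}2^{-\varepsilon k}\|g\|_{L^q(\R^2)} .
\]
\end{theorem}

This is the frequency localised form of the elliptic maximal theorem,
obtained in \cite{LLO1} from a three-parameter local smoothing estimate and
Sobolev embedding; see also \cite{CGY}. A general $\mathcal K$ reduces, by
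compactness and linear changes of variables, to a neighbourhood of any one
ellipse.

The estimate persists if the measure is multiplied by a fixed weight
$W\in C_c^\infty(\R^2)$ and $g$ has Fourier support in
$\{2^{k-1}\le|\xi|\le2^{k+1}\}$. To see this, expand $W$ as a Fourier
integral. The character $e^{i\xi_0\cdot y}$ has the effect of translating
the Fourier support of $g$ by $-\xi_0$. For $|\xi_0|\le2^{k-2}$ the theorem
applies. For larger $|\xi_0|$ the maximal operator has the trivial bound
$O(|\xi_0|)$, which suffices because $\widehat W$ decays rapidly.

\begin{lemma}\label{rotation lemma}
There is $\varepsilon'>0$ such that
$\|M_jf\|_q\lesssim2^{-\varepsilon'j}\|f\|_q$ for all $j\ge1$.
\end{lemma}

\begin{proof}
Let $\ud V$ be the invariant probability measure on the Grassmannian of
two-dimensional subspaces $V$ of $\R^n$. By polar coordinates,
\[
\sigma_B*f=c_n\int\sigma_B^V*f\,\ud V,\qquad
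\sigma_B^V*f(x):=\int_Vf(x-y)W(y)\,\delta(y\cdot By-1)\,\ud y .
\]
Here $W$ is a smooth, compactly supported radial function equal to
$|y|^{n-2}$ for $1\le|y|\le2\kappa$. The restrictions to $V$ of the forms
in $\cB$ lie in a compact set which does not depend on $V$.

Let $\pi_V$ be the orthogonal projection onto $V$, let
$m:=\lfloor j/4\rfloor$, and let $L_V$ be the multiplier operator with
symbol $\eta(2^{-m}|\pi_V\xi|)$. Decompose $I-L_V$ into the multipliers
$\beta(2^{-k}|\pi_V\xi|)$ with $k>m$, and apply the weighted form of
Theorem \ref{planar theorem} on each translate of $V$. This gives
\[
\Big\|\sup_B|\sigma_B^V*(I-L_V)P_jf|\Big\|_q
\lesssim2^{-\varepsilon m}\|f\|_q
\]
uniformly in $V$.

It remains to estimate
\[
Zf:=\int\sup_B|\sigma_B^V*L_VP_jf|\,\ud V .
\]
Clearly $\|Zf\|_\infty\lesssim\|f\|_\infty$. Smoothing $\sigma_B^V$ at scale
$2^{-m}$ within $V$ produces a function bounded by $C2^m(1+|y|)^{-3}$,
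uniformly in $B$. Hence
\[
\|Zf\|_2^2\lesssim2^{2m}\int\|L_VP_jf\|_2^2\,\ud V .
\]
If $|\xi|\sim2^j$, then the set of $V$ with $|\pi_V\xi|\le2^{m+1}$ has
measure $O(2^{2(m-j)})$. Plancherel's theorem now gives
\[
\|Zf\|_2\lesssim2^{2m-j}\|f\|_2\le2^{-j/2}\|f\|_2 .
\]
By interpolation $\|Zf\|_q\lesssim2^{-j/q}\|f\|_q$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{Lp proposition}}
The kernel of $f\mapsto\sigma_B*P_jf$ is bounded by
\[
C_N2^j\big(1+2^j\dist(y,\operatorname{supp}\sigma_B)\big)^{-N}
\]
for every $N$. It follows that $\|M_jf\|_\infty\lesssim\|f\|_\infty$ and
\[
M_jf\lesssim\cM f+\sum_{i=1}^j2^{i-j}N_{2^i}f .
\]
By Proposition \ref{shell L2}, $\|M_jf\|_2\lesssim j^{3/2}\|f\|_2$.
Interpolate Lemma \ref{rotation lemma} with the $L^2$ bound when $p<q$, and
with the $L^\infty$ bound when $p>q$. \qed

\section{Necessary conditions}\label{necessity section}

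In the first two examples we exhibit a nonnegative $f\in L^p$, the
increasing limit of continuous compactly supported functions, whose maximal
function is infinite on a set of positive measure. By monotone convergence
this excludes the a priori estimate.

\subsection{Axis-parallel ellipsoids}
This Knapp-type obstruction is known (see \cite{HZ}); we include it for
completeness. For $x\in[1,2]^n$ set $t_i^2:=x_i(x_1+\dots+x_n)$. The
ellipsoid
\[
\sum_i(y_i-x_i)^2/t_i^2=1
\]
passes through the origin, with normal parallel to $e:=(1,\dots,1)$ there.
Its curvatures are bounded uniformly in $x$. So, for a large constant $C$,
its points $y\ne0$ near the origin lie in
\[
\Omega:=\{y:\ 0<|y|<1/2,\ |y\cdot e|<C|y|^2\}.
\]
The function
$f(y):=|y|^{1-n}(\log\frac1{|y|})^{-1}\one_\Omega(y)$ has infinite integral
over each of these ellipsoids. Also,
\[
\|f\|_p^p\lesssim\int_0^{1/2}s^{\,n-(n-1)p}
\Big(\log\frac1s\Big)^{-p}\,\ud s<\infty
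\qquad\text{for }p\le\frac{n+1}{n-1}.
\]
This completes the proof of Theorem \ref{strong theorem}.

\subsection{General ellipsoids}
Let $\Sigma:=\{y:|y|=1,\ y_n=1/2\}$ and $d(y):=\dist(y,\Sigma)$. Since
$\Sigma$ has codimension two, the function
\[
f:=d^{-1}\Big(\log\frac1d\Big)^{-1}\one_{\{0<d<1/10\}}
\]
belongs to $L^p$ for $p\le2$. Its integral over any ellipsoid containing
$\Sigma$ is infinite. For small $x$ consider the polynomial
\[
|y|^2-1+\frac{2(y_n-\frac12)}{\frac12-x_n}\,x\cdot(y-x).
\]
It vanishes on $\Sigma$, its gradient in $y$ vanishes at $y=x$, and it
tends to $|y|^2-1$ as $x\to0$. For all sufficiently small $x$, its zero set
is therefore an ellipsoid centred at $x$ which contains $\Sigma$ and has
eccentricity less than $\kappa$. Thus $M_\kappa f=\infty$ near the origin.
This completes the proof of Theorem \ref{general theorem}.

\medskip
\noindent{\it Remark.} A further obstruction appears in low dimensions. For
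small $b\in\R^n$ consider the ellipsoids
\[
|y|^2-1+(y_n-1)\,b\cdot(y-e_n)=0 .
\]
The map from $b$ to the centre has differential
$b\mapsto\frac12(b+b_ne_n)$ at $b=0$, so the centres fill a neighbourhood
of the origin. Each ellipsoid stays within $O(\delta)$ of the unit sphere
over the cap of radius $\delta^{1/3}$ about $e_n$. Testing $M_\kappa$ on
the indicator function of a $C\delta$-neighbourhood of this cap shows that
$p\ge\frac{n+2}{n-1}$ is necessary. For $n=3$ this is the condition
$p\ge5/2$ mentioned in the introduction.

\appendix
\section{Integrals with quadratic phases}

\begin{lemma}\label{quadratic lemma}
Let $a$ range over a bounded subset of $C^\infty(\R^n)$, with support in
$\{|u|\le R_0\}$. For a symmetric matrix $C$ and $w\in\R^n$ put
\[
J:=\int e^{i(u\cdot Cu+2w\cdot u)}a(u)\,\ud u .
\]
\begin{enumerate}[i)]
\item Let $\mu_i$ be the eigenvalues of $C$, and let $w_i$ be the
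coordinates of $w$ in a corresponding orthonormal eigenbasis. Then
\[
|J|\lesssim\prod_{i=1}^n(1+|\mu_i|+|w_i|)^{-1/2}.
\]
\item If $\|C\|\le|w|/(2R_0)$, then $|J|\lesssim_N(1+|w|)^{-N}$ for every
$N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any interval $I\subseteq[-R_0,R_0]$ we have
\[
\Big|\int_Ie^{i(\mu u^2+2wu)}\,\ud u\Big|\lesssim(1+|\mu|+|w|)^{-1/2}.
\]
This follows from the trivial bound and van der Corput's lemma
\cite[Chapter VIII]{Stein93}, applied with the second derivative if
$|w|\le2R_0|\mu|$ and with the first derivative otherwise. For i), rotate
so that $C$ is diagonal, and write $a(u)$ as the integral of
$\partial_1\cdots\partial_na$ over $\prod_i[-R_0,u_i]$. By Fubini's
theorem, $J$ is a superposition of products of the integrals just
estimated, with bounded total weight.

In case ii), the gradient of the phase has modulus at least $|w|$ on the
support of $a$, and all its derivatives are $O(|w|)$. Repeated integration
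by parts gives the bound.
\end{proof}

\end{document}
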